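\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cS}{\mathcal S}\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}\newcommand{\cJ}{\mathcal J}\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}\newcommand{\cP}{\mathcal P}
\newcommand{\fz}{\mathfrak z}\newcommand{\fm}{\mathfrak m}
\newcommand{\sa}{\mathsf a}\newcommand{\sg}{\mathsf b}\newcommand{\sy}{\mathsf y}
\newcommand{\sK}{\mathsf K}\newcommand{\sM}{\mathsf M}\newcommand{\sN}{\mathsf N}
\newcommand{\lla}{\langle\!\langle}\newcommand{\rra}{\rangle\!\rangle}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\sgn}{sgn}
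\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[The logarithmic correction to energy superdiffusion]{Energy superdiffusion in a noisy anharmonic lattice field model: the logarithmic correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bernardin, Gon\c calves, Jara and Simon studied a Hamiltonian lattice field with exchange noise and quartic anharmonicity $\gamma$, at zero tension. They proved that for $\gamma_n=o(n^{-1/4})$ the energy correlation converges to a skew $\frac32$-stable kernel in the time scale $n^{3/2}$, and conjectured that this persists up to $\gamma$ of order one. We prove the stable limit for every sequence $\gamma_n\to0$, in the time scale $n^{3/2}(1+\frac{4\sqrt3}{\pi}\gamma_n^2\log n)^{1/4}$. For every fixed $\gamma>0$ we show that the time scale of the energy is $n^{3/2}(\log n)^{1/4}$, and that the Laplace transformed Green--Kubo integral is of exact order $z^{-1/2}|\log z|^{-1/4}$. The conjecture therefore fails at fixed anharmonicity, by a logarithmic factor. In the corrected time scale the correlation is within $O(\gamma^{4/5})$ of the stable kernel.
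\end{abstract}

\maketitle

\section{Introduction}

One dimensional chains of oscillators with several conservation laws transport energy faster than diffusively. Nonlinear fluctuating hydrodynamics \cite{Sp,SS} classifies the possible behaviors by expanding the macroscopic currents to second order. For an even potential at zero tension it predicts a diffusive sound mode and a heat mode which spreads like a $\frac32$-stable process. Spohn points out in \cite{Sp} that the third order of the expansion could add logarithmic corrections.

For harmonic interactions the stable limit is proved in \cite{BGJ}, for the lattice field of \cite{BS}, and in \cite{JKO}. The scaling limits of \cite{BGJS,GH,HO} allow a nonlinearity, provided it vanishes like a power of the scaling parameter. In particular, \cite{BGJS} treats a quartic term of strength $\gamma_n=cn^{-b}$ with $b>\frac14$, and conjectures that the same limit holds for $0\le b\le\frac14$. At fixed nonlinearity there are bounds on the Green--Kubo integral: upper bounds in \cite{BBO}, and bounds between $z^{-1/4}$ and $z^{-1/2}$ for the exponential potential in \cite{BG}.

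This paper determines the time scale of the energy in the model of \cite{BGJS} for every strength of the quartic term. The conjecture holds for all $b>0$ and fails for $b=0$. The transition takes place at $\gamma_n\approx(\log n)^{-1/2}$. The reason is that the current of the sound mode contains a cubic term. This term makes the sound diffusivity at length $r$ grow like $(1+C\gamma^2\log r)^{1/2}$, and a faster damping of sound slows down the heat mode.

The exponent $\frac12$ is the one predicted for driven systems at an inflection point of the flux. For such lattice gases, Quastel and Valk\'o \cite{QV} bound the diffusivity between $\log\log$ and $\log$. Sharp logarithmic laws are known for several critical two dimensional models: the asymmetric exclusion process \cite{Y,M}, the stochastic Burgers equation \cite{CMT}, and diffusion in the curl of the free field \cite{CMOW,ABK}. The model considered here has two additional difficulties. Its noise conserves every sum $\sum_xf(\omega_x)$ and does not control the Hamiltonian vector field. Its two modes travel at different velocities, and the sound velocity depends on the local energy.

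As in \cite{BGJ,BGJS}, the proof solves a Poisson equation for the energy current. Instead of cutting the resulting hierarchy, we solve it approximately at all orders, by a sum over decreasing chains of length scales. The idea of building a corrector as a product over scales, with a running diffusivity, is taken from \cite{CMOW,MOW} and \cite{CMT}. Our block estimates are a form of the multiscale argument of \cite{GJ}. To treat the two difficulties above we use a local normal form based on Stein's equation, and we measure distances with a metric that depends on the energy.

Section \ref{s:model} describes the model and Section \ref{s:results} states the results. Section \ref{s:tools} collects the basic estimates. Section \ref{s:macro} derives the theorems from the approximate Poisson equation, which is solved in Section \ref{s:poisson}. Appendix \ref{a:thermo} computes the coupling constants and Appendix \ref{a:normal} proves the normal form.

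\medskip
\noindent{\bf Notations:} We fix an arbitrary $\gamma_1>0$ and assume $0<\gamma\le\gamma_1$. All constants and all $o(1)$ terms are uniform in this range. We write $f\lesssim g$ for $f\le Cg$, and $f\approx g$ if also $g\lesssim f$. The shift by $x$ is denoted by $\tau_x$.

\section{Model and notations}\label{s:model}

\subsection{The anharmonic lattice field}
Let $V(u)=u^2/2+\gamma u^4/4$ and $\xi_x=V'(\omega_x)$ for $\omega\in\R^\Z$. The generator is $\cL=\cA+\cS$, with
\[
\cA=\sum_x(\xi_{x+1}-\xi_{x-1})\partial_{\omega_x},\qquad \cS=\sum_x\nabla_x,\qquad \nabla_xF(\omega)=F(\omega^{x,x+1})-F(\omega),
\]
where $\omega^{x,x+1}$ is $\omega$ with $\omega_x$ and $\omega_{x+1}$ exchanged. We consider the stationary process of \cite{BGJS} at zero tension, which is the infinite volume limit of the periodic dynamics. Its invariant law is the product measure with marginals proportional to $e^{-V}$. A general inverse temperature $\beta$ reduces to this case by rescaling, with $\gamma$ replaced by $\gamma/\beta$.

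We write $\langle\cdot\rangle$ for the equilibrium average, $P_t$ for the semigroup, and
\[
e_x=V(\omega_x)-\langle V\rangle,\qquad \chi=\langle\omega_0^2\rangle,\qquad \sigma^2=\langle e_0^2\rangle,\qquad c=-2/\chi .
\]
The cubic coupling of the sound mode is
\begin{equation}\label{e:mu}
\mu=\frac1{\chi^4}\bigg(\frac{3\chi^2-\langle\omega_0^4\rangle}{3}+\frac{(\Cov(e_0,\omega_0^2)-\chi)^2}{\sigma^2}\bigg).
\end{equation}
Appendix \ref{a:thermo} shows that $\mu\approx\gamma$ and $\mu=2\gamma+O(\gamma^2)$. We set
\[
\fm=\tfrac{\sqrt3}{\pi}\chi^2\mu^2,\qquad D(r)=(1+2\fm\log r)^{1/2}.
\]

\subsection{Energy correlation field}
For real $f_1,f_2\in C_c^\infty(\R)$ let
\[
\mathbf E^n(t)=\frac1n\sum_{x,y}f_1\big(\tfrac xn\big)f_2\big(\tfrac yn\big)\,\E\big[e_x(t)e_y(0)\big].
\]
The generator of the skew $\frac32$-stable process is $\mathbf L=-\frac1{\sqrt2}((-\Delta)^{3/4}-\nabla(-\Delta)^{1/4})$. It multiplies $e^{ipx}$ by $-|p|^{3/2}(1-i\sgn p)/\sqrt2$.

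\subsection{Notations and definitions}
For a local function, $\|F\|$ is its $L^2$ norm and $\|F\|_{-1,\lambda}^2=\langle\bar F(\lambda-\cS)^{-1}F\rangle$. A \emph{field} of wave number $k$ is a formal sum $F=\sum_xe^{ikx}\tau_x\phi$ with $\phi$ local. Let $F^N$ be its centered partial sum over $1\le x\le N$. Norms of fields are taken per site: $\|F\|$ and $\|F\|_{-1,\lambda}$ are the upper limits of $N^{-1/2}$ times the norms of $F^N$, and $\lla F,F'\rra=\lim N^{-1}\langle F^N\overline{F'^N}\rangle$. Boundary terms from summations by parts do not affect these quantities.

The energy and its current are the fields
\[
\cE=\sum_xe^{ikx}e_x,\qquad \cJ=\sum_xe^{ikx}\xi_x\xi_{x+1}.
\]
They satisfy $\cS\cE=-|1-e^{ik}|^2\cE$ and $\cA\cE=(1-e^{ik})\cJ$. For $k=0$ and $z>0$, the Green--Kubo integral $\kappa(z)$ denotes any limit point, as $N\to\infty$, of
\[
\frac1N\int_0^\infty e^{-zt}\langle\cJ^N\,P_t\cJ^N\rangle\,dt .
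\]

\section{Statement of the main results}\label{s:results}

\subsection{Macroscopic fluctuations}

\begin{theo}[Vanishing anharmonicity]\label{t:weak}
Let $\gamma=\gamma_n$ be any positive sequence tending to $0$, and let
\[
\theta_n=n^{3/2}\Big(1+\tfrac{4\sqrt3}{\pi}\gamma_n^2\log n\Big)^{1/4}.
\]
Then, for every $t\ge0$, $\ \lim_{n\to\infty}\mathbf E^n(t\theta_n)=\frac12\int f_2\,e^{t\mathbf L}f_1$.
\end{theo}

The factor $\frac12$ is the value of $\sigma^2$ at $\gamma=0$. In the time scale $n^{3/2}$, the harmonic limit thus persists when $\gamma_n^2\log n\to0$, and it is slowed down by an explicit factor when $\gamma_n^2\log n$ has a positive finite limit.

\begin{theo}[Fixed anharmonicity]\label{t:fixed}
Fix $\gamma>0$ and let $\theta_n=n^{3/2}(\log n)^{1/4}$.
\begin{enumerate}
\item If $t_n/\theta_n\to0$, then $\mathbf E^n(t_n)\to\sigma^2\int f_1f_2$. In particular the energy does not evolve in the time scale $n^{3/2}$.
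\item If $t_n/\theta_n\to\infty$, then $t_n^{-1}\int_0^{t_n}\mathbf E^n(s)\,ds\to0$.
\item With $\mathfrak c=(2\chi^{3/2}\sigma^2\fm^{1/4})^{-1}$, for every $t\ge0$,
\[
\limsup_{n\to\infty}\Big|\mathbf E^n(t\theta_n)-\sigma^2\int f_2\,e^{t\mathfrak c\mathbf L}f_1\Big|\le C\gamma^{4/5}\|f_1\|_{L^2}\|f_2\|_{L^2}.
\]
\end{enumerate}
\end{theo}

\begin{theo}[Green--Kubo integral]\label{t:gk}
Fix $\gamma>0$. As $z\to0$,
\[
\kappa(z)\approx z^{-1/2}\big(\fm\log z^{-1}\big)^{-1/4}.
\]
Moreover, all limit points of $\chi^2(2z)^{1/2}(\fm\log z^{-1})^{1/4}\kappa(z)$ lie within $C\gamma^{4/5}$ of $1$.
\end{theo}

\begin{rem}
We expect that the errors $C\gamma^{4/5}$ can be replaced by $0$, but we do not prove this. They come from the smallest length scales, where the effective coupling does not vanish when $\gamma$ is fixed. The orders of magnitude in Theorems \ref{t:fixed} and \ref{t:gk} hold without any smallness assumption.
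\end{rem}

\subsection{The approximate Poisson equation}
Let either $z=0$ and $k\ne0$, or $k=0$ and $z>0$. Put
\[
\fz=z-ick,\qquad \lambda=|\fz|^{7/4},\qquad D_0=D(|\fz|^{-1/2}),\qquad \sK=\chi^{-2}(2D_0\fz)^{-1/2}.
\]

\begin{prop}\label{p:main}
For $|\fz|$ small there are fields $u,\cR$ and a number $\mathsf t$ such that
\begin{equation}\label{e:poisson}
\cJ+(\cL-z)u=\mathsf t\,\cE+\cR,\qquad \lla\cR,\cE\rra=0,
\end{equation}
and, as $\fz\to0$,
\[
\|\cR\|_{-1,\lambda}^2\le\delta|\sK|,\qquad \lla u,\cJ\rra=(1+o(1))\sK,\qquad \|u\|\le|\fz|^{-7/8},\qquad |\mathsf t|\le|\fz|^{2/5},
\]
where $\delta=C\gamma^{8/5}+o(1)$.
\end{prop}

\section{Estimate tools}\label{s:tools}

The estimates of this section concern local functions. They apply to fields through their partial sums.

\subsection{Two standard inequalities}
By \cite[Lemma 2.4]{KLO},
\begin{equation}\label{e:kv}
\E\Big|\int_0^tF(\omega(s))\,ds\Big|^2\le Ct\,\|F\|^2_{-1,1/t}.
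\end{equation}
We also use, for real $F$,
\begin{equation}\label{e:res}
\big|\langle F\,(z-\cL)^{-1}F'\rangle\big|^2\le\|F'\|_{-1,z}^2\,\langle F\,(z-\cL)^{-1}F\rangle .
\end{equation}
On a ring this follows from the identity $\langle w(z-\cS)w\rangle=\langle wF\rangle$ for $w=(z-\cL^*)^{-1}F$, and it passes to the infinite volume limit.

\subsection{Orthogonal decomposition and block averages}
Every $F\in L^2$ is an orthogonal sum $\sum_BF_B$ over finite sets $B\subset\Z$, where $F_B$ depends on $(\omega_x)_{x\in B}$ and is centered in each of these variables. The points of $B$ are the \emph{legs} of the component. We say that $F$ has \emph{degree at least $d$} if all its components have at least $d$ legs.

A \emph{divergence} with \emph{flux} $(\psi_x)$ is a sum $\sum_x\nabla_x\psi_x$. Its $\|\cdot\|_{-1,\lambda}$ norm is at most $\sqrt2$ times the norm $(\sum_x\|\psi_x\|^2)^{1/2}$ of the flux. A function is \emph{balanced} on an interval $I$ if its average over the permutations of the sites of $I$ vanishes. For dyadic $R$, let $\Pi_R$ be the average over all permutations which preserve each block of a dyadic partition of $\Z$ into intervals of length $R$.

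\begin{lem}\label{l:blocks}
\begin{enumerate}
\item[(i)] For $\lambda\le1$, $\ \|F\|_{-1,\lambda}\lesssim\sum_{R\le2\lambda^{-1/2}}R\|\Pi_RF\|$.
\item[(ii)] If $F$ depends on the sites of a block $I$ and is balanced on $I$, then it is a divergence whose flux lives in $I$ and has norm $\lesssim\sum_{R\le|I|}R\|\Pi_RF\|$.
\item[(iii)] Suppose that whenever $F_B\ne0$, the set $B$ contains a forest with $q$ edges of lengths at most $\ell_1,\dots,\ell_q$, and at most $n$ legs of $B$ have another leg within distance $2R$. Then
\[
\|\Pi_RF\|^2\le C_q\,(1+n)^{2q}\prod_i\min(1,\ell_i/R)\,\|F\|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The interchange process on $2R$ consecutive sites has spectral gap at least $C^{-1}R^{-2}$ \cite{CLR}, and so does a product of such processes. Hence $(\Pi_R-\Pi_{2R})F$ is a divergence, with a flux of norm $\lesssim R\|\Pi_RF\|$ obtained by permuting legs inside the blocks of length $2R$. Summing over $R$ gives (ii). It also gives (i), since $\|F'\|_{-1,\lambda}\le\lambda^{-1/2}\|F'\|$ for the last average $F'$.

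For (iii), apply the Cauchy--Schwarz inequality to the average over permutations. It bounds $\|\Pi_RF\|^2/\|F\|^2$ by the largest probability that a random block permutation of such a set $B$ contains such a forest. Discard the edges longer than $R$. There are at most $(1+n)^{2q}$ ways to choose the legs which form the other edges. Placing these legs one after another, each edge has conditional probability at most $C_q\ell_i/R$.
\end{proof}

The next lemma controls where the flux lives. It will make different scales orthogonal.

\begin{lem}\label{l:annulus}
Let $F$ be balanced on an interval $I$ of length at most $Cr$. Suppose that its components lie in $I$, have diameter at least $r/C$, and have at least three and at most $C$ legs. Then $F$ is a divergence with a flux of norm $\lesssim\sum_{R\le r}R\|\Pi_RF\|$. The components of the flux have at most $C$ legs, lie within $C'r$ of $I$, and have diameter at least $r/C'$.
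\end{lem}

\begin{proof}
The steps $\Pi_R-\Pi_{2R}$ with $R\le r/(8C)$ reduce the diameter by at most $r/(2C)$. It therefore suffices to construct a flux of norm $\lesssim r\|F\|$.

Expand in an orthonormal basis of one-site functions and fix the $d$ basis functions which occur. We are left with coefficients $F(\mathbf x)$, indexed by their positions, with $\sum_{\mathbf x}F(\mathbf x)=0$. Choose $d$ windows of length $r$ to the right of $I$, at distance at least $r$ from $I$ and from each other. Send $\mathbf x$ to a uniform point $\mathbf y$ of the product of the windows. Move the legs one at a time, starting with the rightmost, and realize each transposition by nearest neighbor exchanges. Since $\sum F(\mathbf x)=0$, telescoping along these paths writes $F$ as a divergence.

The first move increases the diameter. During every later move, two of the legs at rest are at distance at least $r-2$, because $d\ge3$. Each path has length $O(r)$. Each exchange is used by $O(r^{d+1})$ pairs $(\mathbf x,\mathbf y)$, and there are $r^d$ choices of $\mathbf y$. The Cauchy--Schwarz inequality bounds the squared norm of the flux by $Cr^2\|F\|^2$.
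\end{proof}

We apply Lemmas \ref{l:blocks}(ii) and \ref{l:annulus} to sums $\sum_x\Phi(x)\tau_xF$, where $F$ is balanced with range $\ell$ and $\Phi(x)$ does not depend on the sites near $x$. To do so, group the values of $x$ into intervals of length $\ell$ and freeze the sites seen by $\Phi$. The fluxes of the different groups have bounded overlap.

\section{Proof of the macroscopic fluctuations}\label{s:macro}

\subsection{Proof of Theorems \ref{t:weak} and \ref{t:fixed}}
Take $z=0$ in Proposition \ref{p:main}. The scalar product of \eqref{e:poisson} with $\cE$ gives
\[
\mathsf t\sigma^2=\lla u,(\cS-\cA)\cE\rra=-(1-e^{-ik})\lla u,\cJ\rra+O(|k|^{9/8}).
\]
Hence the field $X=\cE+(1-e^{ik})u$ satisfies $\|X-\cE\|\lesssim|k|^{1/8}$ and
\[
\cL X=-\Lambda'\cE+(1-e^{ik})\cR,
\]
where $\Lambda'=(1+o(1))k^2\sK/\sigma^2=(1+o(1))\Lambda$ and
\[
\Lambda=\Lambda(k)=\frac{|k|^{3/2}(1-i\sgn k)}{2\sqrt2\,\chi^{3/2}\sigma^2\,(1+\fm\log|k|^{-1})^{1/4}} .
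\]
Dynkin's formula and \eqref{e:kv} give, for $t\le1/\lambda$,
\begin{equation}\label{e:dynkin}
\Big\|P_t\cE-\cE+\Lambda'\int_0^tP_s\cE\,ds\Big\|\lesssim|k|^{1/8}+(\delta|\Lambda|t)^{1/2}.
\end{equation}
Note that $1/\lambda\gg1/|\Lambda|$. We draw three conclusions.

First, $\|P_t\cE-\cE\|\to0$ if $k\to0$ and $|\Lambda|t\to0$.

Second, $\|t^{-1}\int_0^tP_s\cE\,ds\|\to0$ if $k\to0$ and $|\Lambda|t\to\infty$. For $t\le1/\lambda$, divide \eqref{e:dynkin} by $|\Lambda'|t$. For larger $t$, cut $[0,t]$ into intervals of length between $1/(2\lambda)$ and $1/\lambda$, and use that $P_s$ is a contraction.

Third, Gronwall's lemma gives $\|P_t\cE-e^{-t\Lambda}\cE\|\lesssim\gamma^{4/5}+o(1)$ for $t\le t_1=1/|\Lambda|$. Iterate this in steps of length $t_1$. Since $P_t$ is a contraction and $|e^{-t_1\Lambda}|=e^{-1/\sqrt2}$, the errors form a geometric series. Therefore
\begin{equation}\label{e:uniform}
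\sup_{t\ge0}\|P_t\cE-e^{-t\Lambda}\cE\|\le C\gamma^{4/5}+o(1)\qquad(k\to0).
\end{equation}

The sequence $\E[e_x(t)e_0(0)]$ is square summable by Bessel's inequality. The Fej\'er means of its Fourier series $\widehat C(k,t)$ are $N^{-1}\langle\overline{\cE^N}P_t\cE^N\rangle$. So $|\widehat C|\le\sigma^2$, and the three conclusions give the corresponding bounds on $\widehat C(k,t)$ for almost every $k$. By Parseval's identity,
\[
\mathbf E^n(t)=\frac1{2\pi}\int_{|p|\le\pi n}\widehat f_{1,n}(p)\overline{\widehat f_{2,n}(p)}\,\widehat C(p/n,t)\,dp,\qquad \widehat f_n(p)=\frac1n\sum_xf\big(\tfrac xn\big)e^{-ipx/n}.
\]
The functions $\widehat f_n$ decay rapidly, uniformly in $n$. For $p\ne0$ we have $1+\fm\log|n/p|=(1+o(1))(1+\fm\log n)$. Finally, as $\gamma\to0$, we have $\chi\to1$, $\sigma^2\to\frac12$ and $\fm/\gamma^2\to4\sqrt3/\pi$. Both theorems follow by dominated convergence. \qed

\subsection{Proof of Theorem \ref{t:gk}}
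Take $k=0$. Apply $(z-\cL)^{-1}$ to \eqref{e:poisson}, take the scalar product with $\cJ$, and use \eqref{e:res}. Since $z\ge\lambda$ and $\|\mathsf t\cE\|_{-1,z}^2\lesssim z^{-1/5}=o(\sK)$, we get
\[
\big|\kappa(z)-(1+o(1))\sK\big|\le\big((C\gamma^{8/5}+o(1))\,\sK\,\kappa(z)\big)^{1/2}.
\]
This bounds $\kappa(z)/\sK$ above and below, and its distance to $1$ by $C\gamma^{4/5}+o(1)$. \qed

\section{Solution of the Poisson equation}\label{s:poisson}

\subsection{Strategy of the proof of Proposition \ref{p:main}}
We start from a quadratic polynomial in $\omega$ which solves the equation with diffusivity $D_0$. The nonlinearity acts on it by creating a cubic term, which we remove at each smaller scale $r$ by a cubic polynomial. The nonlinearity acts on these polynomials in turn, and so on. Each of them also feeds back on the previous one and increases its diffusivity by $\fm\log2/D(r)$. This is the equation solved by $D$.

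Sections \ref{ss:local}--\ref{ss:dress} construct $u$. Section \ref{ss:negl} gives a power counting which disposes of most terms, and Sections \ref{ss:main}--\ref{ss:end} estimate the others.

\subsection{Local identities}\label{ss:local}
Let $\cP$ be the algebra generated by the functions $f(\omega_x)$, with $f$ smooth and all its derivatives of polynomial growth. \emph{Even} and \emph{odd} refer to the reflection $\omega_x\mapsto\omega_{-x}$, which anticommutes with $\cA$. \emph{Sign-odd} refers to the map $\omega\mapsto-\omega$, which commutes with $\cA$.

We write $\phi\sim\phi'$ if $\phi-\phi'$ is a finite sum of functions $\nabla_x\psi_x$ with $\psi_x\in\cP$. Permuting finitely many sites does not change the class of a function. In particular, odd functions are $\sim0$. Let $\widetilde\phi(v,e)$ be the average of $\phi$ under the Gibbs measure for which $\omega_0$ has mean $v$ and $e_0$ has mean $e$.

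\begin{lem}\label{l:normal}
Let $\phi\in\cP$ be centered and let $d\ge1$. There are $g,h\in\cP$, of degrees at least $2$ and $d+1$ respectively, such that
\[
\phi+\cA g\sim P+h .
\]
Here $P$ is the Taylor polynomial of order $d$ of $\widetilde\phi$ at the origin, with $v^ie^j$ replaced by a product of $i$ factors $\omega_x$ and $j$ factors $e_x$ at distinct sites. The construction is linear in $\phi$, with bounds uniform in $\gamma$.
\end{lem}

The proof is in Appendix \ref{a:normal}. For $x<y$ put
\[
H_{x,y}=-H_{y,x}=\tfrac12e_x+e_{x+1}+\dots+e_{y-1}+\tfrac12e_y,\qquad H_{x,x}=0 .
\]
Then $\cA H_{x,y}=\tau_y\mathsf j-\tau_x\mathsf j$, where $\mathsf j=\frac12\xi_0(\xi_{-1}+\xi_1)$. Define the even, sign-odd functions
\[
J^0=-2\xi_0,\qquad J=-(2+\alpha H_{-1,1})\xi_0+\alpha\,\mathsf j\,\omega_0 .
\]
By Appendix \ref{a:thermo}, we can choose $\alpha=O(\gamma)$ so that the Taylor polynomial of order three of $\widetilde J$ is $cv-\mu v^3+\mu've^2$. Lemma \ref{l:normal} gives
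\begin{align}
J+\cA g&\sim c\omega_0+\Theta,\qquad \Theta=-\mu\,\omega_{-1}\omega_0\omega_1+\mu'e_{-1}\omega_0e_1+h,\label{e:J}\\
J^0+\cA g^0&\sim c\omega_0+h^0,\qquad \xi_0\xi_1+\cA g^*\sim\chi^{-2}\omega_0\omega_1+h^*,\label{e:J0}
\end{align}
where $h,h^0,h^*$ have degrees at least $4,2,3$. Averaging over the two symmetries, we take $g,g^0$ odd, $h,h^0$ even, and all four sign-odd. Since $J-c\omega_0=O(\gamma)$, the quantities $\mu',g,h$ and the flux in \eqref{e:J} are $O(\gamma)$.

\subsection{The kernels}\label{ss:kernels}
Put $W(r)=\exp((\log r)^{1/10})$ and $\eta(r)=(\log r)^{-4}$. Cutoff functions are smooth, even, take values in $[0,1]$, and are rescalings of fixed functions.

\emph{The quadratic kernel.} Let $\zeta=(\fz/2D_0)^{1/2}$ and $r_0=1/|\zeta|$. The function $G_0(y)=e^{-\zeta|y|}/(4\chi^2D_0\zeta)$ satisfies
\[
\fz G_0-2D_0G_0''=\chi^{-2}\delta_{y=0},\qquad 2G_0(0)=\sK .
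\]
With $\eta=\eta(r_0)$, multiply $G_0'$ by a cutoff equal to $1$ for $\eta r_0\le|y|\le r_0/\eta$ and to $0$ outside $\eta r_0/2\le|y|\le2r_0/\eta$. Let $G$ be the even, compactly supported primitive of this product, multiplied by the constant $1+O(\eta^2)$ which makes $\fz\sum_{y\ne0}G(y)=\chi^{-2}$. Set
\[
Q_{r_0}(x)=-2e^{ikx}\sum_yG'(y-x)\omega_y,\qquad \sN=\|Q_{r_0}(0)\| .
\]
Then $\sN^2D_0\approx r_0/D_0\approx|\sK|$.

\emph{The cubic kernels.} For $(x_1,x_2,x_3)\in\R^3$ with mean $\bar x$, let $\rho^2=\sum_i(x_i-\bar x)^2$. Let $\varphi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For dyadic $r$ define
\[
\Gamma_r=-\frac{\mu}{2\pi\sqrt3\,D(r)}\int_\rho^\infty\big(\varphi(t/r)-\varphi(2t/r)\big)\frac{dt}t,\qquad
\delta_r=-\frac{\partial_\rho\,\varphi(\rho/r)}{2\pi\sqrt3\,\rho}.
\]
In the variables $(x_2-x_1,x_3-x_1)$, the area element is $\sqrt3$ times the polar one. So $\delta_r$ is a probability density, and
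\begin{equation}\label{e:Gamma}
D(r)\Delta\Gamma_r=\mu(\delta_{r/2}-\delta_r),\qquad -6\chi^2\mu\,\Gamma_r=\frac{\fm\log2}{D(r)}\quad\text{for }\rho\le r/2 .
\end{equation}
Let
\[
\widehat Q_r(x)=3\sum_{y,y'}\partial_1\Gamma_r(x,y,y')\,\omega_y\omega_{y'} .
\]
Define $Q_r(x)$ in the same way, with an additional symmetric cutoff. It equals $0$ when one of the three mutual distances is below $\eta(r)r$, and $1$ when all three exceed $2\eta(r)r$. Both $\widehat Q_r(0)$ and $Q_r(0)$ are odd, and
\[
\|\widehat Q_r\|\lesssim\gamma/D(r),\qquad \|\widehat Q_r-Q_r\|\lesssim\eta(r)^{1/2}\gamma/D(r).
\]

\emph{Chains.} Fix a large constant $s_*$. Let $\cC(r)$ be the set of dyadic $s$ such that
\[
\max(s_*,W(r))\le s\le r/W(r).
\]
A \emph{chain} is a sequence $(r_0,r_1,\dots,r_m)$ with $r_l\in\cC(r_{l-1})$. Define
\[
\Psi_r(x)=\sum Q_{r_0}(x)Q_{r_1}(x)\cdots Q_{r_{m-1}}(x),
\]
where the sum runs over the chains with $m\ge1$ and $r_m=r$. The factors of each product depend on disjoint annuli around $x$. We also put $\Psi_{r_0}=1$ and $\widehat Q_{r_0}=Q_{r_0}$.

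\begin{lem}\label{l:Psi}
For $r<r_0$ and all real $x$, $\ \|\Psi_r(x)\|^2\lesssim\sN^2D_0/D(r)$.
\end{lem}

\begin{proof}
We have $\Psi_r=\sum_{s:\,r\in\cC(s)}\Psi_sQ_s$. Ordering the legs by their distance to $x$ shows that the term $s=r_0$ is orthogonal to the others, and that two other terms $s,s'$ are orthogonal unless $s/s'\in\{\frac12,1,2\}$. In that case their scalar product factorizes, and $\langle Q_sQ_{s'}\rangle\ge0$. Hence
\[
\|\Psi_r\|^2\le\sN^2+\sum_{r<s<r_0}\epsilon_s\|\Psi_s\|^2,\qquad \epsilon_s=\sum_{s'}\langle Q_sQ_{s'}\rangle .
\]
The functions $\varphi(\rho/s)-\varphi(2\rho/s)$ form a partition of unity, and $(\partial_1\rho)^2$ has angular mean $\frac13$. Comparing sums with integrals,
\[
\epsilon_s\le\frac{18\chi^2\mu^2}{12\pi^2D(s)D(s/2)}\cdot\frac{2\pi\sqrt3\log2}{3}\Big(1+\frac Cs\Big)=\frac{\fm\log2}{D(s)D(s/2)}\Big(1+\frac Cs\Big).
\]
Since $D(s)^2-D(s/2)^2=2\fm\log2$, this gives $1+\epsilon_s\le(1+C/s)D(s)/D(s/2)$. The product over $s$ telescopes, and $D(r_0)\approx D_0$.
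\end{proof}

\emph{Smeared currents.} Let $\varpi_s=s^{-1}\varpi(\cdot/s)$, where $\varpi$ is a smooth even probability density supported in $1\le|y|\le2$. Put
\[
Y_r=\omega_0\sum_{0,y,y'\text{ distinct}}\delta_r(0,y,y')\omega_y\omega_{y'},\qquad
Z_r=\omega_0\sum_{y,y'}\varpi_r(y)\varpi_{r^{3/4}}(y'-y)e_ye_{y'} .
\]
We normalize both so that their coefficients add up to one. This multiplies them by $1+O(1/r)$. Let $\vartheta_r$ be the primitive of $\varpi_r-\varpi_{2r}$ which is supported in $r\le|y|\le4r$.

The field $u$ is built from the polynomials
\begin{gather*}
U_{r_0}=\sum e^{ikx}G(y-x)\,\omega_x\omega_y,\qquad U_r=\sum\Psi_r(x)\Gamma_r(x,y,y')\,\omega_x\omega_y\omega_{y'},\\
U_r'=\frac{\mu'}c\sum\Psi_r(x)\vartheta_r(y-x)\varpi_{r^{3/4}}(y'-y)\,\omega_xe_ye_{y'} .
\end{gather*}
The sums run over all $x,y,y'$, without any condition of distinctness.

\subsection{Correction of the polynomials}\label{ss:dress}
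The polynomial $U_{r_0}$, and the contribution of each chain to $U_r$, have the form $\sum K(x_1,\dots,x_n)\omega_{x_1}\cdots\omega_{x_n}$. The kernel $K$ is smooth, and equals $e^{ikx_1}$ times a translation invariant function. We call the variables $x_l$ \emph{slots}, and $x_1=x$ the \emph{root}. For local functions $\phi_l$ define
\begin{equation}\label{e:bracket}
K[\phi_1,\dots,\phi_n]=\sum_{x_1,\dots,x_n}\ \sum_{q=0}^3\frac{\alpha^q}{q!}\sum_{i_1,\dots,i_q}H_{x_1,x_{i_1}}\cdots H_{x_1,x_{i_q}}\,\partial_{i_1}\cdots\partial_{i_q}K\ \prod_l\tau_{x_l}\phi_l .
\end{equation}
This is the expansion to third order of $K$ when distances are measured in the coordinate $\sy_x=x+\alpha H_{0,x}$. We write $K[\,]$ if every slot carries $\omega_0$, and $K[\phi]_l$ if slot $l$ carries $\phi$ and the others carry $\omega_0$. The corrected polynomial is
\[
u_K=K[\,]+\sum_l(\partial_lK)[g]_l+ik\,K[g^0-g]_1 .
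\]
For the kernels of $U_r'$ we use the same formula with $\alpha=0$ and $g=g^0$, summing only over the slots which carry $\omega$. Let $u_r$ and $u_r'$ be the corrected versions of $U_r$ and $U_r'$, and set
\[
u=\sum_xe^{ikx}\tau_xg^*+u_{r_0}+\sum_{r<r_0}(u_r+u_r').
\]
One more small correction is added in Section \ref{ss:end}.

A \emph{term} is a summand of the type occurring in \eqref{e:bracket}, summed over the positions. Its kernel may carry a bounded number of further derivatives and of factors $k$ or $z$. Its slots carry sign-odd local functions from a fixed finite list, except that two slots may be tied to the same site and carry one local function together. Each factor $H_{x_1,x_i}$ comes with its own derivative $\partial_i$. The arguments of the kernel may be shifted, so that Taylor remainders are averages of terms. The \emph{order} of a term is
\[
\sa=\#\{\text{derivatives}\}+2\,\#\{\text{factors }k,z\}-\tfrac12\,\#\{\text{factors }H\}.
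\]
In a \emph{flux term}, one slot is pinned at $x$ instead of being summed, and $\dv$ denotes the corresponding divergence. Thus $\dv[F\psi]=\sum_x\nabla_x(F(x)\tau_x\psi)$. Let $\psi^0=\frac12(\omega_1-\omega_0)$, so that $\nabla_0\psi^0=\omega_0-\omega_1$.

\begin{lem}\label{l:action}
There is a local function $\psi^1=O(\gamma)$ such that, for the kernels of $U_{r_0}$ and $U_r$,
\begin{equation}\label{e:action}
(\cL-z)u_K=-\fz K[\,]+\sum_l(\partial_lK)[\Theta]_l+\sum_l\dv(\partial_lK)[\psi^0+\psi^1]_l+\mathrm{Rem}.
\end{equation}
The remainder consists of divergences of flux terms of order at least $2$, of terms of order at least $\frac52$, and of terms of order $2$ of the following kinds:
\begin{enumerate}
\item[(a)] a factor $k$, and a function of degree at least $2$ at the root;
\item[(b)] two derivatives, and two tied slots carrying a centered function;
\item[(c)] two derivatives, with $g$ in one slot and $J$ in another.
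\end{enumerate}
\end{lem}

\begin{proof}
We compute with formal power series in the parameter $\alpha$ of $\sy_x$. Cutting the series at third order changes the result only by terms with three factors $H$ and a further derivative. These have order at least $\frac52$.

The operator $\cA$ is a derivation, and $\cA\sy_x=\alpha(\tau_x\mathsf j-\mathsf j)$. The part $-\alpha\mathsf j$ is common to all slots and drops out by translation invariance. For a single slot, a summation by parts gives
\begin{align*}
\cA\sum_xf(\sy_x)\omega_x&=\sum_x\big\{-(f(\sy_{x+1})-f(\sy_{x-1}))\xi_x+\alpha f'(\sy_x)\,\omega_x\tau_x\mathsf j\big\}\\
&=\sum_x\big\{f'(\sy_x)\tau_xJ+f''(\sy_x)\tau_xJ'\big\}+O(f'''),\\
\cA\sum_xf'(\sy_x)\tau_xg&=\sum_x\big\{f'(\sy_x)\tau_x\cA g+\alpha f''(\sy_x)\tau_x(\mathsf j g)\big\}.
\end{align*}
The local functions $J'$ and $\mathsf jg$ are odd. The action of $\cA$ on the other slots of $(\partial_lK)[g]_l$ produces the terms (c) and terms of order $3$.

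The factor $e^{ikx_1}$ is not deformed. This adds $ikK[J^0-J]_1$, up to terms of order $3$. Together with the last summand of $u_K$, it puts at the root a function $\sim h^0-\Theta$, which gives (a). Next, insert \eqref{e:J}. The parts $c\omega_0$ add up to $ick\,K[\,]$, because $\sum_l\partial_lK=ikK$.

It remains to treat the local functions which are $\sim0$: those from \eqref{e:J} and \eqref{e:J0}, and the odd functions above. Let $\sum_b\nabla_b\psi_b$ be such a function, placed in slot $l$, with the $\psi_b$ chosen symmetrically under the reflection. Let $F_x$ be the sum over the other slots when $x_l=x$. Then
\[
F_x\,\tau_x\nabla_b\psi_b=\nabla_{x+b}(F_x\tau_x\psi_b)-(\nabla_{x+b}F_x)\,\tau_x\big(\psi_b(\omega^{b,b+1})\big).
\]
The first part is a divergence, with a flux of the same order as the original term. In the second part, the exchange either moves $\sy_x$ or acts on another slot. The latter case also produces a derivative, since $\nabla_b\sum_yf(\sy_y)\omega_y$ is $f'$ times a local function, up to $O(f'')$. So the order increases by at least one.

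When the original order is $1$, the new local coefficients of order $2$ are odd, because the function in \eqref{e:J} is even. If two slots are tied, the coefficient is therefore centered, which is case (b). Otherwise it is $\sim0$, and a second use of the product rule leads to order $3$.

Finally, $\cS u_K$ is the divergence of $-\frac12\nabla_xu_K$. By the same expansion, the part of order one of this flux carries $\psi^0+O(\gamma)$.
\end{proof}

\subsection{Negligible terms}\label{ss:negl}
Fix a chain with $m\ge1$, and write $r=r_m$ and $r'=r_{m-1}$. The three slots of $\Gamma_r$ are \emph{inner}. The slots of $Q_{r_l}$, $l<m$, are \emph{outer}, at \emph{level} $l$. Cut each factor $H$ attached to an outer slot at distance $20r$ from the root, and call its near part inner and its far part outer. Expand $\partial_1$ by the Leibniz rule. Count $k$ and $z$ as two outer derivatives at level $0$, which is justified by $|\fz|=2D_0r_0^{-2}$. Every term is then a sum of products of an inner and an outer factor, which depend on disjoint sites. Accordingly, $\sa=\sa_i+\sa_o$.

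Let $j$ be the smallest level which carries a derivative, with $j=m$ if there is none, and let $r^*=r_j$. We fix $r_j,\dots,r_m$ and sum over the rest of the chain. For $j\ge1$ this produces the independent factor $\Psi_{r^*}$, which is bounded by Lemma \ref{l:Psi}. Put
\[
\sM=\gamma\,\sN\sqrt{D_0}\ \prod_{l=j}^m(\log r_l)^C,\qquad \varrho=\min(1,r'/r^*)^{1/2},
\]
where $C$ may change from line to line. A term is \emph{negligible} if, for a fixed $\epsilon>0$,
\[
\|T\|_{-1,\lambda}\le\sM\prod_{l=j}^mW(r_l)^{-\epsilon}.
\]
Given $r_l$, there are $O(\log r_l)$ choices of $r_{l+1}$. So, for $s_*$ large, all negligible terms together have norm at most $C\gamma\sN\sqrt{D_0}$. We write $\simeq$ for equality up to negligible terms.

Since $r_{l+1}\le r_l/W(r_l)$ and $r\ge W(r')$, a bound $\sM\varrho\,r^{-\epsilon}$ or $\sM\varrho\,(r/r')^\epsilon$ implies negligibility. We also use repeatedly that $\log r_{l-1}\le(\log r_l)^{10}$.

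\emph{Counting.} The inner factor is a sum of products of $q$ centered local functions: one for each slot, and one $e_y$ for each factor $H$. Group them into clusters of overlapping supports and expand each cluster into components. This splits the term into boundedly many \emph{pieces}.

Suppose that, in a given piece, $q_0$ clusters are replaced by their means and $q_1$ clusters leave legs. A cluster of the first kind has at least two members, so $q_2=q-2q_0-q_1\ge0$. Also $q_1\ge1$, because the inner factor is sign-odd. Up to translations there are $O(r^{q_1-1})$ sets of legs, and each arises from $O(r^{q_0})$ values of the summation variables. Therefore, even if all coefficients are replaced by their absolute values, the norm per site is
\[
\lesssim\gamma\,r^{-\#\{\text{inner derivatives}\}}\,r^{(q_1-1)/2+q_0}=\gamma\,r^{1-\sa_i}\,r^{-q_2/2}.
\]
The legs inside the clusters are joined by a forest with $q_3$ edges of bounded length, where $q_3$ is the number of legs minus $q_1$. We call $\sg_i=(q_2+q_3)/2$ the \emph{inner gain} of the piece.

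The outer factor is counted in the same way. Its slots are far apart and sign-odd, so each leaves a leg. Up to powers of $\log r_l$, a derivative at level $l$ contributes $r_l^{-1}$, and a factor $H$ attached to this level contributes $r_l^{1/2}$. Each $e_y$ which falls on a slot costs at least $(r')^{-1/2}$. The \emph{outer gain} $\sg_o$ is half the number of these $e_y$, plus half the number of bounded edges. Put $\sg=\sg_i+\sg_o$.

We record one consequence of the definitions. If a cluster contains a function of degree at least $d$, and otherwise only one-site functions, then it contributes at least $(d-1)/2$ to the gain. Indeed, each one-site function removes at most one leg.

The slots of level $l$ are at distance at least $\eta(r_l)r_l/2$ from all other slots. Hence at most $C\log(Rr^*)$ legs have another leg within distance $2R$. For the same reason, a set of legs splits into an inner and an outer part in at most $(\log r^*)^C$ ways. For each splitting we use Minkowski's inequality in the inner summation variables, and independence. With Lemma \ref{l:blocks}(iii), this gives for every piece
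\begin{equation}\label{e:size}
\|\Pi_RT\|\le\sM\varrho\ r^{1-\sa_i}(r')^{-\sa_o}\min(R,r)^{-\sg_i}R^{-\sg_o},\qquad R\le r'.
\end{equation}
For a flux term, multiply the pinned function by an independent random sign attached to the bond. The same count then bounds the norm of the flux by $\sM\varrho\,r^{1-\sa}(r/r')^{\sa_o}$.

\begin{lem}\label{l:negl}
A flux term has a negligible divergence if $\sa\ge\frac32$ or $\sa=\sa_o=1$. A piece with $\sa\ge1$ and $\sa+\sg\ge2$ is negligible in each of the following cases:
\begin{enumerate}
\item[(i)] $\sa>1$, $\sa+\sg>2$, and either $\sa_o\ge1$ or the inner factor is odd about the root;
\item[(ii)] $\sa_o\ge1$ and $\sa_o+\sg_o>1$;
\item[(iii)] $\sa_o\ge1$ and the piece has at least two inner legs.
\end{enumerate}
Moreover, suppose that a term $T$ has at least three inner legs, and that its legs contain two edges of lengths at most $\ell_1,\ell_2\lesssim r$. Then
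\begin{equation}\label{e:three}
\|T\|_{-1,\lambda}\le(\log r^*)^C\sqrt{\ell_1\ell_2}\ \|T\| .
\end{equation}
\end{lem}

\begin{proof}
The statement on fluxes follows from the bound just given. For the pieces we use Lemma \ref{l:blocks}(i). The product of $R$ and the right side of \eqref{e:size} is piecewise a power of $R$. Its values at $R=1,r,r'$ are $\sM\varrho$ times
\begin{equation}\label{e:values}
\Big(\frac r{r'}\Big)^{\sa_o}r^{1-\sa},\qquad \Big(\frac r{r'}\Big)^{\sa_o}r^{2-\sa-\sg},\qquad \Big(\frac r{r'}\Big)^{\sa_o+\sg_o-1}r^{2-\sa-\sg}.
\end{equation}

Suppose that $\sa_o\le\frac12$ in case (i). Then the inner factor is odd, hence balanced, and it lies within $4r$ of the root. By Lemma \ref{l:blocks}(ii) only the scales $R\lesssim r$ contribute. The first two values in \eqref{e:values} are small enough.

Now let $\sa_o\ge1$. The first two values are at most $r/r'$. The third is at most $r^{-1/2}$ in case (i), and at most $(r/r')^{1/2}$ in case (ii). In case (iii), an edge between two inner legs improves \eqref{e:size} by $(r/R)^{1/2}$ for $R\ge r$, with the same result. It remains to show that the scales $R>r'$ cost only a power of $\log r^*$.

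If $m\ge2$, there is an inner leg, there are two legs of level $m-1$, and there is a leg of level $m-2$. Joining them multiplies the bound at $R=r'$ by
\[
(\log R)^C\,\frac{r'}R\,\min\Big(1,\frac{r_{m-2}}R\Big)^{1/2}.
\]
This suffices, because $\log r_{m-2}\le(\log r')^{10}$. If $m=1$ and there are at least three legs, two edges suffice, because $\log\lambda^{-1}\lesssim\log r_0$.

The last possibility is that $m=1$, with one inner leg and one outer leg. Let $i$ be the number of derivatives falling on $G'$. On each half-line, the coefficient of the outer leg is $G^{(i+1)}(y-x)$ times a polynomial in $y-x$. This polynomial counts the positions of the groups of factors $e$ replaced by their means, so its degree is at most $i/2$. If $i\ge1$, the integral over each half-line vanishes, since $G'$ has compact support away from $0$. If $i=0$, the two half-lines cancel, since $G'$ is odd. The lattice sum differs from the integral by $O(r_0^{-10})$, by smoothness. Up to this error, which is bounded using $\|T\|_{-1,\lambda}\le\lambda^{-1/2}\|T\|$, the piece is balanced. By Lemma \ref{l:blocks}(ii), only the scales $R\lesssim r_0/\eta(r_0)$ contribute.

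To prove \eqref{e:three}, note that $R\prod_i\min(1,\ell_i/R)^{1/2}\le\sqrt{\ell_1\ell_2}$. An edge to a leg of level $m-1$ makes the sum over $R$ converge, at the cost of a power of $\log r'\le(\log r^*)^{10}$.
\end{proof}

\subsection{The main terms}\label{ss:main}
The following three lemmas concern the scales $r<r_0$.

\begin{lem}\label{l:cubic}
We have
\[
(\cL-z)u_r\simeq\sum_x\Psi_r(x)\widehat Q_r(x)\tau_x\Theta+\dv\big[\Psi_r\widehat Q_r(\psi^0+\psi^1)\big]+\frac{\fm\log2}{D(r)}\dv[\Psi_r\psi^0].
\]
\end{lem}

\begin{proof}
We go through \eqref{e:action}. Consider first a term with $\sa_o\le\frac12$, other than a flux. If a Taylor remainder has shifted the root in its outer kernel, shift it back, at the price of a term with one more outer derivative. Once the term is grouped with its mirror image, its inner factor is odd about the root. Indeed, $\Gamma_r$ is even, $\cA$ anticommutes with the reflection, and all expansions were made symmetrically. So the condition of Lemma \ref{l:negl}(i) on the inner factor always holds.

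The terms (a) and (b) have gain at least $\frac12$. So do the terms (c), except for the pieces in which $g$ and $J$ are replaced together by their mean. Since $g$ is odd and $J$ is even, $\sum_y\langle g\,\tau_yJ\rangle=0$, and a Taylor expansion raises the order of these pieces to $3$. Thus the remainder is negligible. The term $\fz K[\,]$ is negligible by (ii).

The terms containing $\Theta$ have gain at least $1$. They are negligible by (i) if they contain a factor $H$, and by (ii) if $\Theta$ is in an outer slot. Suppose now that $\Theta$ is in an inner slot $x_l$ and that the derivative falls on $\Gamma_r$. Replace $\Psi_r(x_1)$ by $\Psi_r(x_l)$. By Taylor's formula, the error has $\sa_o\ge1$ and $\sa_i=0$. It has at least two inner legs, because $\partial\Gamma_r$ vanishes when all three slots are close. So it is negligible by (iii). By the symmetry of $\Gamma_r$, the three inner slots together give the first term of the statement. The same replacement in the flux gives the second.

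Finally, suppose that $\Theta$ is at the root and that the derivative falls on $\Psi_r$. By (iii), only the pieces with a single inner leg matter. They arise when $\omega_y\omega_{y'}$ cancels two factors of $-\mu\,\omega_{-1}\omega_0\omega_1$. By \eqref{e:Gamma} they add up to
\[
\frac{\fm\log2}{D(r)}\sum_x\partial_x\Psi_r(x)\,\frac{\omega_{x-1}+\omega_x+\omega_{x+1}}3 .
\]
Up to two outer derivatives, this sum equals $\sum_x\Psi_r(x)(\omega_x-\omega_{x+1})=\dv[\Psi_r\psi^0]$.
\end{proof}

\begin{lem}\label{l:sources}
We have
\begin{align*}
\mu\sum_x\Psi_r(x)\tau_x(Y_{r/2}-Y_r)&\simeq D(r)\dv[\Psi_r\widehat Q_r\psi^0],\\
\mu'\sum_x\Psi_r(x)\tau_x(Z_r-Z_{2r})&\simeq-(\cL-z)u_r' .
\end{align*}
\end{lem}

\begin{proof}
All terms below have at least three inner legs, so that \eqref{e:three} applies. Sizes are given in units of $\sM$.

For the first relation, restrict $U_r$ to distinct $x,y,y'$, and apply the exchange generator to its three inner legs. The result is a divergence. Its flux is $\Psi_r\widehat Q_r\psi^0$, up to errors of norm $r^{-1/2}$ and $r/r^*$, where the second arises only with an outer derivative. Its kernel is $\Psi_r(x)\Delta\Gamma_r$, up to three errors. The first is $O(r^{-3})$. The second is $O(1/(rr^*))$ and has an outer derivative. The third is $O(r^{-2})$ and is supported where two legs are adjacent; there the first derivatives cancel, because the coefficient is symmetric in the three legs. By \eqref{e:three}, these errors cost $r^{-1}$, $r/r^*$ and $r^{-1}$. The normalization of $Y_r$ costs $r^{-1}$. Now use \eqref{e:Gamma}.

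For the second relation, compute as in Lemma \ref{l:action}, using \eqref{e:J0}. Only the slots carrying $\omega$ are transported. Their derivatives add up to $ik-\partial_y-\partial_{y'}$, which produces
\[
-\fz U_r'-\mu'\sum\Psi_r(x)(\varpi_r-\varpi_{2r})(y-x)\,\varpi_{r^{3/4}}(y'-y)\,\omega_xe_ye_{y'} .
\]
The sum on the right differs from the one in the statement by the replacement of $\varpi_{r^{3/4}}$ by $\varpi_{(2r)^{3/4}}$ in $Z_{2r}$. The difference of these two densities has zero mass on each half-line. So, up to normalization errors, the discrepancy is a divergence in $y'$, with a flux of norm $r^{-1/8}$.

The polynomial $U_r'$ has norm $r^{1/8}$, and its slots do not overlap. Each derivative contributes at most $r^{-3/4}$, and an outer derivative at most $1/r^*$. Hence the fluxes have norm at most $r^{-5/8}$. Every other term is of one of two types. It may have one derivative and a function of degree at least $2$, namely $h^0$ or the energy current $\xi_0\xi_1$. Then \eqref{e:three} with $(\ell_1,\ell_2)=(C,Cr^{3/4})$ gives $r^{-1/4}$. Or it may have two derivatives, or a factor $\fz$. Then $(\ell_1,\ell_2)=(Cr^{3/4},Cr)$ gives $r^{-1/2}$. An outer derivative improves these bounds by a factor $r/r^*$.
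\end{proof}

Let $s_-$ and $s_+$ be the smallest and largest elements of $\cC(r)$. Put
\[
\Theta_-=-\mu Y_{s_-/2}+\mu'Z_{s_-},\qquad \Theta_+=-\mu Y_{s_+}+\mu'Z_{2s_+},\qquad E_r=\widehat Q_r(0)\Theta-Q_r(0)(\Theta_--\Theta_+).
\]
If $\cC(r)$ is empty, which happens only for bounded $r$, put $E_r=\widehat Q_r(0)\Theta$. The difference $\Theta_--\Theta_+$ is the sum over $s\in\cC(r)$ of $-\mu(Y_{s/2}-Y_s)+\mu'(Z_s-Z_{2s})$. It is therefore taken care of by Lemma \ref{l:sources}, and $E_r$ is the part of the current which is not corrected.

We say that a flux is \emph{at scale $r$} if, in each of its components at a bond $x$, one of the $C$ legs nearest to $x$ is at a distance between $r/C$ and $Cr$. A given component can be at scale $r$ for only boundedly many dyadic $r$. Hence the squared norm of a sum of fluxes at different scales is at most a constant times the sum of their squared norms.

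\begin{lem}\label{l:E}
The field $\sum_x\Psi_r(x)\tau_xE_r$ is a divergence. Its flux is at scale $r$ and has norm $\lesssim\|\Psi_r\|\,\gamma^2D(r)^{-1}\log W(r)$.
\end{lem}

\begin{proof}
For bounded $r$ this follows directly from Lemma \ref{l:annulus}. Otherwise write
\[
E_r=Q_r(\Theta-h-\Theta_-)+\big\{Q_r\Theta_++(\widehat Q_r-Q_r)(\Theta-h)+\widehat Q_rh\big\}.
\]
All components have boundedly many legs, so Lemma \ref{l:blocks}(iii) holds without logarithmic loss.

The function $\Theta-h-\Theta_-$ is balanced and has range $O(s_-)$. Apply Lemma \ref{l:blocks}(ii), with $\Psi_rQ_r$ as the frozen factor. Each dyadic $R$ contributes $O(\gamma)$, which gives $\gamma\log s_-\lesssim\gamma\log W(r)$. The legs of $Q_r$ are not moved, so the flux is at scale $r$.

The expression in braces is odd, hence balanced. In each of its components one leg is at distance of order $r$ from the root, because $\partial_1\Gamma_r$ vanishes for $\rho\le r/2$ and $\sum_y\partial_1\Gamma_r(0,y,y)=0$. At least two legs are close to the root. So Lemma \ref{l:annulus} applies. We estimate its sum over $R$ in units of $\gamma^2/D(r)$.

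The function $Y_s$ has norm $O(1/s)$ and two edges of length $O(s)$. The function $Z_s$ has norm $O(s^{-7/8})$ and edges of lengths $O(s^{3/4})$ and $O(s)$. Hence $Q_r\Theta_+$ contributes $O(1+\log(r/s_+))=O(\log W(r))$.

In the other two summands, consider first the pieces in which a slot of the quadratic factor meets the support of $\Theta$. They have norm $O(r^{-1/2})$ and a bounded edge, so they contribute $O(1)$. The rest of $\widehat Q_rh$ has three bounded edges and contributes $O(1)$. The rest of $(\widehat Q_r-Q_r)(\Theta-h)$ has two bounded edges and contributes $O(\eta(r)^{1/2}\log r)=O(1)$.
\end{proof}

\subsection{End of the proof}\label{ss:end}

\emph{The quadratic polynomial.} The counting of Section \ref{ss:negl} applies to $u_{r_0}$, with two inner slots and $r=r_0$. The proof of Lemma \ref{l:cubic} gives
\begin{equation}\label{e:top}
(\cL-z)u_{r_0}=-\fz U_{r_0}+\sum_xQ_{r_0}(x)\tau_x\Theta+\dv\big[Q_{r_0}(\psi^0+\psi^1)\big]+\mathrm{Rem}'.
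\end{equation}
Here $\mathrm{Rem}'$ consists of fluxes of order at least $\frac32$, and of pieces with $\sa\ge\frac32$ and $\sa+\sg\ge\frac52$.

In this paragraph we omit powers of $\log r_0$. The fluxes have norm $\sN r_0^{-1/2}$. The pieces satisfy $R\|\Pi_RT\|\le\sN r_0^{-1/2}$ for $R\le r_0$. If a piece has at least two legs, this bound grows at most like $(R/r_0)^{1/2}$ for larger $R$. Since $\lambda^{-1/2}\le r_0^{7/4}$, such pieces have $\|\cdot\|_{-1,\lambda}$ norm at most $\sN r_0^{-1/8}$. The pieces with one leg have $L^2$ norm at most $\sN r_0^{-3/2}\le r_0^{-1}$, and so does the diagonal part of $\fz U_{r_0}$. We set all components with one leg aside until the end.

By \eqref{e:J0} and Lemma \ref{l:blocks}, adding $(\cL-z)\sum_xe^{ikx}\tau_xg^*$ to $\cJ$ replaces it by $\frac1{2\chi^2}\sum_xe^{ikx}\omega_x(\omega_{x-1}+\omega_{x+1})$. The error is $O(\log r_0)=o(\sN)$. Define $E_{r_0}$ as above. The proof of Lemma \ref{l:E}, with Lemma \ref{l:blocks}(ii) in place of Lemma \ref{l:annulus}, bounds its flux by $C\sN\gamma\log W(r_0)$.

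\emph{Summation over the scales.} Put
\[
\widetilde D(r)=1+\sum_{s\in\cC(r)}\frac{\fm\log2}{D(s)} .
\]
We have $dD/d\log r=\fm/D$, and $D(r)-D(s)\le(2\fm\log(r/s))^{1/2}$ for $s\le r$. Therefore
\begin{equation}\label{e:D}
|\widetilde D(r)-D(r)|\lesssim\gamma\log W(r),\qquad |\widetilde D(r_0)-D_0|\lesssim\gamma\log W(r_0).
\end{equation}
Now add \eqref{e:top} and Lemmas \ref{l:cubic} and \ref{l:sources}, using $\Psi_s=\sum_{r:\,s\in\cC(r)}\Psi_rQ_r$. The contribution of a scale $r<r_0$ to $\cJ+(\cL-z)u$ is
\[
\sum_x\Psi_r(x)\tau_xE_r+\dv\Big[\Psi_r\Big\{\big((1-D(r))\widehat Q_r+(\widetilde D(r)-1)Q_r\big)\psi^0+\widehat Q_r\psi^1\Big\}\Big].
\]
By \eqref{e:D} and Lemma \ref{l:E}, this is a divergence with a flux at scale $r$, of norm $\lesssim\|\Psi_r\|\gamma^2D(r)^{-1}\log W(r)$. Lemma \ref{l:Psi} bounds the squared norm of the total flux by a constant times
\begin{equation}\label{e:sum}
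\sN^2D_0\sum_{i\ge1}\frac{\gamma^4\,i^{1/5}}{(1+\gamma^2i)^{3/2}}\lesssim\gamma^{8/5}\,\sN^2D_0 .
\end{equation}

At the scale $r_0$, the term $E_{r_0}$ and the flux $Q_{r_0}\psi^1$ contribute at most $C\sN\gamma\log W(r_0)$. We sum by parts in $\widetilde D(r_0)\dv[Q_{r_0}\psi^0]$. The error has $L^2$ norm at most $\sN r_0^{-2}(\log r_0)^C$, hence $\|\cdot\|_{-1,\lambda}$ norm $o(\sN)$. What remains is
\[
\sum_xe^{ikx}\omega_x\sum_{y\ne0}w(y)\,\omega_{x+y},\qquad w(y)=\frac{\mathbf 1_{|y|=1}}{2\chi^2}-\fz G(y)+2\widetilde D(r_0)\Delta G(y),
\]
where $\Delta$ is the lattice Laplacian. By the normalization of $G$, the sum of $w$ over each half-line vanishes. So this is a divergence, whose flux is given by the tail sums of $w$. For $y>0$ we have $\fz\int_y^\infty G_0=-2D_0G_0'(y)$. The tail sums therefore have $\ell^2$ norm
\[
\lesssim\big(|\widetilde D(r_0)-D_0|+D_0\,\eta(r_0)^{1/2}\big)\sN\lesssim\big(\gamma\log W(r_0)+o(1)\big)\sN .
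\]
Finally, $\gamma^2\log^2W(r_0)=\gamma^2(\log r_0)^{1/5}\lesssim\gamma^{8/5}D_0$. Combining this with \eqref{e:sum} and with the negligible terms, we find that the components of $\cJ+(\cL-z)u$ with at least two legs have squared $\|\cdot\|_{-1,\lambda}$ norm at most $(C\gamma^{8/5}+o(1))\sN^2D_0$. Recall that $\sN^2D_0\approx|\sK|$.

\emph{Components with one leg.} Chains with $m\ge1$ always leave two legs: one inner and one at level $0$. The part with one leg of a divergence is $O(|k|)$ times its flux. So the part with one leg of $\cJ+(\cL-z)u$ is $\sum_xe^{ikx}\phi(\omega_x)$, where $\phi$ is a combination of boundedly many fixed functions, with coefficients at most $r_0^{-1}(\log r_0)^C$. Moreover $\phi$ is invariant under $\omega\mapsto-\omega$.

By Lemma \ref{l:normal} with $d=1$, a last correction of $u$, of this size, reduces $\phi$ to a multiple of $e_0$. By Lemma \ref{l:blocks}, the error is at most $r_0^{-1}\lambda^{-1/4}(\log r_0)^C=o(1)$. We let $\mathsf t$ be the coefficient of $\cE$ in the resulting field, and $\cR$ the rest. This gives \eqref{e:poisson}, with the stated bounds on $\cR$ and $\mathsf t$.

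The counting of Section \ref{ss:negl} gives $\|u\|\le\sN r_0(\log r_0)^C\le|\fz|^{-7/8}$. It remains to evaluate $\lla u,\cJ\rra$, which involves only components supported on two adjacent sites. Every term of $u$ which contains a derivative of $G$ has two distant legs, and does not contribute. This includes all chains with $m\ge1$. Since $\langle\omega_0\xi_0\rangle=1$, the polynomial $U_{r_0}$ contributes $(1+e^{ik})G(1)=(1+o(1))\sK$. The remaining terms contribute $O(1)$. Proposition \ref{p:main} is proved. \qed

\appendix

\section{The coupling constants}\label{a:thermo}

Consider the Gibbs measure with marginals proportional to $\exp(-(V(u)-pu)/\mathsf T)$. Under it, $\xi_0$ has mean $p$, and $\Cov(f(\omega_0),\xi_0)$ is $\mathsf T$ times the mean of $f'$. So the means of $e_0\xi_0$ and of $\mathsf j\omega_0$ are $ep+\mathsf Tp$ and $p(vp+\mathsf T)$. This gives
\[
\widetilde J=-2p(1+\alpha e)+\alpha vp^2 .
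\]
The function $p(v,e)$ is odd in $v$:
\[
p=v/\chi+p_{11}ve+p_{30}v^3+p_{12}ve^2+\cdots .
\]
All the nonlinear coefficients are $O(\gamma)$, because $\xi_0-\omega_0/\chi=O(\gamma)$. The choice $\alpha=-\chi p_{11}$ cancels the term $ve$ in $\widetilde J$. The coefficient of $v^3$ is then $-\mu$, with $\mu=2p_{30}+p_{11}/\chi$. Equivalently, $p=v/\chi+\mu v^3/2+O(v^4)$ along the curve $e=v^2/(2\chi)$, which is the isentrope to this order.

Put $a=\Cov(e_0,\omega_0^2)-\chi$ and $\kappa_4=\langle\omega_0^4\rangle-3\chi^2$. When $\mathsf T-1=O(p^2)$, the cumulant expansion gives
\[
v=\big(\chi+a(\mathsf T-1)\big)p+\tfrac16\kappa_4p^3+O(p^5),\qquad e=\sigma^2(\mathsf T-1)+\tfrac12(a+\chi)p^2+O(p^4).
\]
On the above curve $\mathsf T-1=-ap^2/(2\sigma^2)+O(p^4)$. Hence
\[
v=\chi p+\Big(\frac{\kappa_4}6-\frac{a^2}{2\sigma^2}\Big)p^3+O(p^5),
\]
and inverting this relation yields \eqref{e:mu}.

The identities $\langle\omega_0\xi_0\rangle=1$ and $\langle\omega_0^3\xi_0\rangle=3\chi$ imply
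\[
-\kappa_4=\gamma\big(\langle\omega_0^2\rangle\langle\omega_0^6\rangle-\langle\omega_0^4\rangle^2\big).
\]
The bracket is positive by the Cauchy--Schwarz inequality, and equals $6$ at $\gamma=0$. Also $a=O(\gamma)$. Therefore $\mu\approx\gamma$ on $(0,\gamma_1]$, and $\mu=2\gamma+O(\gamma^2)$.

\section{Proof of Lemma \ref{l:normal}}\label{a:normal}

Let $f$ be a one-site function in $\cP$ which is orthogonal to $1$, $\omega_0$ and $e_0$. Stein's equation $\psi'-V'\psi=f$ has the solution
\[
\psi(u)=-\int_u^\infty f(t)e^{V(u)-V(t)}\,dt=\int_{-\infty}^uf(t)e^{V(u)-V(t)}\,dt .
\]
Use the first formula for $u\ge0$ and the second for $u\le0$. In both cases $V(t)-V(u)\ge(t-u)^2/2$, so $\psi$ has polynomial growth, uniformly in $\gamma$. By the equation, so do its derivatives. Integration by parts gives
\[
\langle\psi\rangle=-\langle\omega_0f\rangle=0,\qquad \langle\psi'\rangle=\langle V'\psi\rangle=-\langle e_0f\rangle=0 .
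\]
The function $g_f=\psi(\omega_0)\omega_1$ has degree $2$, and
\[
\cA g_f=\psi'(\omega_0)\,\omega_1(\xi_1-\xi_{-1})+\psi(\omega_0)(\xi_2-\xi_0).
\]
Since $\langle\omega_1\xi_1\rangle=1$, the part of $\cA g_f$ with at most one leg is $(\psi'-V'\psi)(\omega_0)=f(\omega_0)$.

We now treat the components of $\phi$ with $n$ legs, for $n=1,\dots,d$ in turn. Each is a finite sum of products of centered one-site functions. Decompose each factor into a combination of $\omega_x$ and $e_x$, plus a function $f$ as above. A product which contains such an $f$ is $\sim f(\omega_0)F$, where $F$ has $n-1$ legs, placed far from the origin. The function
\[
\cA(g_fF)=(\cA g_f)F+g_f\,\cA F
\]
equals $f(\omega_0)F$ plus a function of degree at least $n+1$, because $\cA F$ has degree at least $n-1$ when the legs of $F$ are far apart. Subtracting it removes the product and changes only components with more legs.

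After step $d$ we have $\phi+\cA g\sim P+h$, where $P$ is a combination of products of at most $d$ factors $\omega_x$ and $e_x$ at distinct sites, and $h$ has degree at least $d+1$. Divergences and $\cA g$ have mean zero under every Gibbs measure, while $\widetilde h=O(|(v,e)|^{d+1})$. So $\widetilde P$ is the Taylor polynomial of $\widetilde\phi$. \qed

\end{document}
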